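\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\maj}{maj}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\poly}{poly}

\begin{document}

\title{The round complexity of locally optimal cuts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that finding a locally optimal cut in an $n$-vertex network
takes $\Theta(\sqrt n)$ rounds of communication, for algorithms that
succeed with probability $2/3$. Deterministically,
$O(\sqrt{n\log^* n})$ rounds suffice. The previous upper bound for
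arbitrary graphs was the trivial $O(n)$.

For maximum degree $\Delta$ we give an $O(\Delta\log^3 n)$-round
algorithm. For $676\le\Delta\le\sqrt n$ we prove a lower bound of
$\Omega(\Delta\log(2n/\Delta^2))$, which holds also for randomized and
quantum algorithms. The upper bounds extend to graphical potential
games.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

A cut in a graph is \emph{locally optimal} if every vertex has at least
half of its neighbors on the other side. Such cuts are the pure
equilibria of the simplest graphical potential game, in which each player
wants to disagree with her neighbors. A central planner finds one by
moving unhappy players until none is left. The task is harder when the
players have to find the cut themselves, by exchanging messages along the
edges, since a single move can set off a chain of moves across the whole
network.

How many rounds of communication do the players need? Balliu, Boudier,
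d'Amore, Kuhn, Olivetti, Schmid and Suomela~\cite{BBD} recently gave the
first nontrivial algorithm. On graphs with $n$ vertices and maximum
degree $\Delta$ it takes $O(\Delta^2\log^6 n)$ rounds with randomness,
and $\Delta^2\log^8 n\cdot\poly(\log\log n)$ rounds without. They also
proved a lower bound of $\Omega(\min\{\Delta,\sqrt n\})$. They left
several questions open. For unbounded degrees, their bounds are
polynomially far apart; on arbitrary graphs the complexity could be
anywhere between $\sqrt n$ and $n$. For bounded degrees, the best
randomized lower bound was $\Omega(\log\log n)$, and they asked whether
this is the truth. No nontrivial quantum lower bound was known for
bounded degrees.

We answer these questions in Theorems~\ref{thm:sqrt}, \ref{thm:polylog}
and~\ref{thm:lower}, as follows.
\begin{enumerate}
\item On arbitrary graphs the complexity is $\Theta(\sqrt n)$ for success
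  probability $2/3$. There is also a deterministic algorithm that takes
  $O(\sqrt{n\log^* n})$ rounds.
\item On graphs of maximum degree $\Delta$, $O(\Delta\log^3 n)$ rounds
  suffice with high probability, and
  $\Delta\log^4 n\cdot\poly(\log\log n)$ rounds suffice
  deterministically. Hence, up to logarithmic factors, the complexity is
  $\min\{\Delta,\sqrt n\}$.
\item For $676\le\Delta\le\sqrt n$, randomized and even quantum
  algorithms need $\Omega(\Delta\log(2n/\Delta^2))$ rounds. In particular
  they need $\Omega(\log n)$ rounds on graphs of bounded degree.
\end{enumerate}

Part of our analysis resembles an argument of Babichenko and Tamuz~\cite{BT}. They
write the potential of a graphical game as a sum of local potentials, and
weight each one by $\lambda^{j}$, where $j$ is its distance from a fixed
player $k$. When $\lambda$ is close to one, a move that gains a definite
amount does not lose under the new weights. It follows that $k$ moves
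many times only if the graph grows quickly around her. We prove a similar
statement for joint moves of many players. For a suitably chosen joint
move, we show that a player can be drawn in from distance $t$ only if the
ball of radius $t$ around her is large. The ball must have exponential
size if degrees are bounded, and quadratic size in any graph
(Proposition~\ref{prop:growth}). The quadratic bound is the source of the
$\sqrt n$. In our randomized algorithm for bounded degrees, every player
optimizes her own distance-weighted potential directly.

Two smaller gaps remain, and we do not close them. On arbitrary graphs,
our bounds for deterministic algorithms, and for error probability $1/n$,
differ by a factor of $\sqrt{\log^* n}$. On graphs of bounded degree, our
bounds differ by a factor of $\log^2 n$ with randomness, and by about
$\log^3 n$ without.

\subsection{Related Literature.}

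Potential games were introduced by Monderer and Shapley~\cite{MS}.
Exponentially decaying weights were used to study majority dynamics by
Moran~\cite{Moran}, Ginosar and Holzman~\cite{GH} and Tamuz and
Tessler~\cite{TT}, and were extended to graphical potential games
in~\cite{BT}. Conley and Tamuz~\cite{CT} use them to find Borel locally
optimal cuts, also called unfriendly partitions, in graphs of
subexponential growth.

The closest work is that of Balliu et al.~\cite{BBD}. From it we take the
idea of making only those joint moves whose gain per player exceeds a
threshold, and of raising the threshold from phase to phase so that later
moves stay confined. Optimizing against such a linear penalty is also the
device behind Ekeland's variational principle~\cite{Ekeland}. The
quadratic growth bound, the decomposition into scales in
Section~\ref{sec:sqrt}, and the convexity argument in
Section~\ref{sec:polylog} are, to our knowledge, new. The random choice
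of leaders in Section~\ref{sec:polylog} is the clustering of Miller, Peng
and Xu~\cite{MPX} in a slightly different form. That clustering is used
in~\cite{BBD} as well.

For bounded degrees, the earlier lower bounds of $\Omega(\log n)$ for
deterministic algorithms and $\Omega(\log\log n)$ for randomized ones are
due to Balliu, Hirvonen, Lenzen, Olivetti and Suomela~\cite{BHL}. Our
lower bound uses two ingredients from~\cite{BBD}: chains of layers of
decreasing size, and the fact that twins of odd degree lie on the same
side. Simulating circuits by local optima goes back, for weighted cuts,
to Sch\"affer and Yannakakis~\cite{SY}. What we add is an amplifier that
needs no common reference for the two sides of the cut.

Chang and Dolatabadi~\cite{CD} show that the dependence on $\Delta$
disappears if each vertex needs only a $(1/4-\varepsilon)$ fraction of
its neighbors on the other side. Their algorithm is deterministic and
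takes $\widetilde O(\log^2 n)$ rounds. We reach the fraction
$1/2-\varepsilon$, with a higher power of $\log n$
(Corollary~\ref{cor:polylog}).

\section{Example.}
\label{sec:example}

We begin with two informal illustrations of how one player's choice can
affect distant players.

Place the players on a path, and let each choose $0$ or $1$. Every edge
whose ends agree contributes $1/2$ to the potential, and every player who
chooses $1$ contributes $1/4$. The all-zero profile is an equilibrium.
But if the first player is switched to $1$, then the second gains by
following her, then the third, and so on to the end of the path.

This cascade draws on potential that was available all along. An interval
of $\ell$ players could have gained at least $\ell/4-1$ by switching
together. Our algorithms make such joint moves in advance. They maintain
a profile from which no coalition can gain more than a small amount per
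member.

Influence can travel even from such a profile, if it is paid for at the
source. Consider the following graph, similar to one in~\cite{BBD}. It
has layers of sizes $t,t-1,\ldots,1$, with all edges present between
consecutive layers. If the largest layer lies on one side of a locally
optimal cut, then the next layer lies on the other side, and so on down
to the last vertex. Influence has traveled a distance of about $t$, using
about $t^2/2$ vertices. Proposition~\ref{prop:growth} shows that it
cannot be carried much more cheaply.

\section{Definitions.}

\subsection{Games.}
Let $G=(V,E)$ be a simple graph with $n\ge2$ vertices, which are the
players. Write $B(A,r)$ for the set of vertices within distance $r$ of a
vertex or set $A$. The \emph{weak diameter} of a set is the largest
distance in $G$ between two of its members.

Each player $v$ has a finite set of strategies, and a profile $a$ assigns
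her a strategy $a_v$. A \emph{game} on $G$ is given by a potential
\[
  \Phi(a)=\sum_{C\in\cC}\Phi^C(a).
\]
Here $\cC$ is a family of at most $n^2$ nonempty cliques of $G$, possibly
with repetitions. The \emph{local potential} $\Phi^C$ takes values in
$[0,1]$ and depends only on the strategies of the players in $C$. The
gain of a player from a unilateral move is the change in $\Phi$.
By~\cite{BT}, the potential of every graphical potential game is a sum
over cliques, so only the normalization and the bound on $|\cC|$ are
restrictions.

Let $d(v)$ be the number of members of $\cC$ that contain $v$. We may
assume that $d(v)\ge1$, by adding a zero local potential if needed. The
game is \emph{pairwise} if the members of $\cC$ are distinct and have at
most two elements.

\begin{definition}
  A profile is an \emph{$\varepsilon$-equilibrium} if no player can gain
  more than $\varepsilon$ by changing her strategy. It is a
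  \emph{relative $\varepsilon$-equilibrium} if no player $v$ can gain
  more than $\varepsilon d(v)$.
\end{definition}

In the \emph{cut game} the strategies are $\pm1$, and each edge has local
potential $1$ if its ends differ and $0$ otherwise. Gains are integers.
Therefore every $\frac12$-equilibrium, and every relative
$\frac1{2\Delta}$-equilibrium, is a locally optimal cut.

\subsection{Distributed algorithms.}
We work in the LOCAL model~\cite{Linial}. Each player has a unique
identifier of $O(\log n)$ bits. She knows $n$, the parameters of the
problem (such as $\varepsilon$ or $\Delta$), and the local potentials in
which she appears. In each round, neighbors exchange arbitrary messages.
Local computation is free, and in a randomized algorithm the players have
private sources of randomness. After the last round each player announces
her strategy. We take $\log^*$ to be at least $1$.

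An algorithm is \emph{non-signaling with locality $T$} if, for every set
$A$ of players, the joint law of their outputs depends only on the
parameters and on the radius-$T$ neighborhood of $A$, with its labels.
Every $T$-round randomized or quantum algorithm has this property, even
with shared randomness or prior entanglement~\cite{GKM}.

\subsection{Stable profiles.}
Fix a function $\mu\colon V\to[1,\infty)$, and write
$\mu(A)=\sum_{v\in A}\mu(v)$. We will take either $\mu\equiv1$ or
$\mu=d$. For profiles $a$ and $b$ let $D(a,b)=\{v: a_v\ne b_v\}$. Then
\begin{equation}\label{eq:triangle}
  \mu(D(a,c))\le\mu(D(a,b))+\mu(D(b,c)).
\end{equation}

\begin{definition}
  A profile $a$ is \emph{$\theta$-stable on $X\subseteq V$} if
  \[
    \Phi(b)-\Phi(a)\le\theta\,\mu(D(a,b))
  \]
  for every profile $b$ with $D(a,b)\subseteq X$.
\end{definition}

Every profile is $0$-stable on the empty set. A profile that is
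$\varepsilon$-stable on $V$ is an $\varepsilon$-equilibrium if
$\mu\equiv1$, and a relative $\varepsilon$-equilibrium if $\mu=d$.

\section{Releasing players.}

Our deterministic algorithms start with all players frozen, and release
them in batches. Throughout this section $a$ is $\theta$-stable on $X$,
the batch is a set $Q\subseteq V$, and $\eta>0$.

\begin{definition}
  A \emph{release of $Q$ with increment $\eta$} is a profile $b$ that
  maximizes
  \begin{equation}\label{eq:objective}
    \Phi(b)-\Phi(a)-(\theta+\eta)\,\mu(D(a,b))
  \end{equation}
  subject to $D(a,b)\subseteq X\cup Q$.
\end{definition}

\begin{lemma}\label{lem:stable}
  Every release $b$ is $(\theta+\eta)$-stable on $X\cup Q$.
\end{lemma}
\begin{proof}
  If $D(b,c)\subseteq X\cup Q$ then also $D(a,c)\subseteq X\cup Q$. By
  the maximality of $b$ and by~\eqref{eq:triangle},
  \begin{align*}
    \Phi(c)-\Phi(b)&\le(\theta+\eta)\big[\mu(D(a,c))-\mu(D(a,b))\big]\\
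    &\le(\theta+\eta)\,\mu(D(b,c)).\qedhere
  \end{align*}
\end{proof}

\subsection{Weights and growth.}
A release is defined by a global optimization. The next result shows that
it nevertheless stays close to $Q$, unless the graph grows quickly.

\begin{proposition}\label{prop:growth}
  Let $b$ be a release and let $S=D(a,b)$. Then every component of $G[S]$
  meets $Q$. Suppose further that $k\in S$ and $\dist(k,Q)\ge t$, where
  $t$ is a positive integer.
  \begin{enumerate}
  \item If $\mu=d$, then $d(B(k,t))\ge(1+\eta/2)^t$.
  \item If the game is pairwise, $\mu\equiv1$, $\eta\le1$ and $t$ is
    even, then $|B(k,t)|\ge\eta t^2/16$.
  \end{enumerate}
\end{proposition}

We first prove an inequality for arbitrary weights. It says that the
increment $\eta$ has to be paid for by the variation of the weights
across cliques.

\begin{lemma}\label{lem:weights}
  If $w\colon V\to[0,\infty)$ vanishes on $Q$, then
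  \[
    \eta\sum_{v\in S}w(v)\mu(v)\le
    2\sum_{C\in\cC\,:\,C\cap S\ne\emptyset}
    \Big(\max_{C\cap S}w-\min_{C\cap S}w\Big).
  \]
\end{lemma}
\begin{proof}
  Let $A\subseteq S\setminus Q$, so that $A\subseteq X$. Let $b'$ agree
  with $b$ on $A$ and with $a$ elsewhere. Let $b''$ agree with $b$ on
  $S\setminus A$ and with $a$ elsewhere. The stability of $a$ and the
  maximality of $b$ give
  \[
    \Phi(b')-\Phi(a)\le\theta\mu(A),\qquad
    \Phi(b)-\Phi(b'')\ge(\theta+\eta)\mu(A).
  \]
  Subtracting, we get
  \[
    \eta\mu(A)\le\sum_{C\in\cC}
    \big[\Phi^C(b)-\Phi^C(b'')-\Phi^C(b')+\Phi^C(a)\big].
  \]
  A term vanishes unless $C$ meets both $A$ and $S\setminus A$, and every
  term is at most $2$. Hence
  \begin{equation}\label{eq:cut}
    \eta\mu(A)\le2\cdot\#\{C\in\cC : C\text{ meets both }A\text{ and }
    S\setminus A\}.
  \end{equation}
  Apply this to $A=\{v\in S: w(v)>\tau\}$ and integrate over $\tau\ge0$.
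\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:growth}]
  A clique meets at most one component of $G[S]$. A component disjoint
  from $Q$ would therefore violate~\eqref{eq:cut}.

  For (1), we use the weights of~\cite{BT}, shifted so that they vanish
  on $Q$. Let $\lambda=(1+\eta/2)^{-1}$ and
  \[
    w(v)=\max\{\lambda^{\dist(k,v)}-\lambda^t,\,0\}.
  \]
  Suppose that $w$ is not constant on $C\cap S$. Then the distances from
  $k$ to the members of $C\cap S$ take two values $j-1$ and $j$, with
  $1\le j\le t$. The term of $C$ in Lemma~\ref{lem:weights} is
  $\lambda^{j-1}-\lambda^j=\frac\eta2\lambda^j$. Charge it to a member of
  $C\cap S$ at distance $j$. Each $v$ is charged at most $d(v)$ times,
  and $k$ is never charged. With $A=S\cap B(k,t)$ we obtain
  \[
    \sum_{v\in A}\big(\lambda^{\dist(k,v)}-\lambda^t\big)d(v)
    \le\sum_{v\in A\setminus\{k\}}\lambda^{\dist(k,v)}d(v).
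  \]
  That is, $\lambda^t d(A)\ge d(k)\ge1$.

  For (2), let $s_i$ be the number of members of $S$ at distance $i$ from
  $k$, and let $T_i=s_0+\cdots+s_i$. For $i<t$, let $w$ be the indicator
  of $B(k,i)$. At most $s_is_{i+1}$ edges join $S\cap B(k,i)$ to the rest
  of $S$, and so
  \[
    \eta T_i\le2s_is_{i+1}\le\tfrac12(s_i+s_{i+1})^2.
  \]
  Taking $i=2j+1$ gives
  \[
    T_{2j+2}\ge T_{2j}+\sqrt{2\eta T_{2j}}
    \qquad\text{whenever }2j+2\le t.
  \]
  We claim that $T_{2j}\ge\eta j^2/4$ whenever $2j\le t$. For $j\le2$
  this holds because $T_{2j}\ge1\ge\eta$. For $j\ge2$ the induction step
  follows from $j/\sqrt2\ge(2j+1)/4$. The case $j=t/2$ proves (2).
\end{proof}

\subsection{Computing a release.}

\begin{lemma}\label{lem:compute}
  Suppose that every release of $Q$ changes strategies only inside a set
  $Y$, and that every component of $G[Y]$ has weak diameter at most $W$.
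  If each player knows her strategy in $a$ and whether she is in $X$, $Q$
  and $Y$, then a release can be computed in $O(W+1)$ rounds.
\end{lemma}
\begin{proof}
  It suffices to maximize~\eqref{eq:objective} subject to
  $D(a,b)\subseteq Y\cap(X\cup Q)$. A clique meets at most one component
  of $G[Y]$, so the objective is then a sum of independent terms, one for
  each component. Every player in $Y$ collects the data of her component
  and of its neighbors, and maximizes the corresponding term. Ties are
  broken by a fixed rule, using the identifiers.
\end{proof}

\section{Equilibria on arbitrary graphs.}
\label{sec:sqrt}

The main theorem of this paper makes no assumption on the graph.

\begin{theorem}\label{thm:sqrt}
  Let $0<\varepsilon\le1$. An $\varepsilon$-equilibrium of a pairwise
  game on $n$ players can be computed deterministically in
  \[
    O\Big(\sqrt{\varepsilon^{-1}\,n\log^* n}\Big)
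  \]
  rounds. For every $0<\delta<1/2$, it can be computed with probability
  at least $1-\delta$ in
  \[
    O\Big(\sqrt{\varepsilon^{-1}\,n\log^*(1/\delta)}\Big)
  \]
  rounds.
\end{theorem}

We give the proof in Section~\ref{sec:sqrt-proof}. For the cut game,
the theorem matches the lower bound of~\cite{BBD}, which is also the case
$\Delta=\lfloor\sqrt n\rfloor$ of Theorem~\ref{thm:lower} below.

\begin{corollary}
  With success probability $2/3$, both the randomized and the quantum
  round complexity of finding a locally optimal cut are
  $\Theta(\sqrt n)$. The deterministic complexity is $\Omega(\sqrt n)$
  and $O(\sqrt{n\log^* n})$.
\end{corollary}

\subsection{Proof of Theorem~\ref{thm:sqrt}.}
\label{sec:sqrt-proof}

We sort the players by the last radius at which their balls have cubic
volume. Players of the same radius can be released in a bounded number of
batches. The increments needed are proportional to the radius, so they
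form a geometric series. The players of very large radius use up so much
volume that they can all be released at once.

Take $\mu\equiv1$. Let $L=\log^* n$ in the deterministic case and
$L=\log^*(1/\delta)$ in the randomized case. We may assume that
$\delta\ge1/n$, since otherwise the deterministic algorithm is fast
enough. In particular $L\le n$. Let $R\ge2$ be the least power of two
with $R^2\ge n/(\varepsilon L)$, and set
\[
  \kappa=\frac{\varepsilon}{2^{24}R}.
\]
Both $RL$ and $n/(\varepsilon R)$ are $O(\sqrt{nL/\varepsilon})$. It is
therefore enough to use $O(RL+n/(\varepsilon R))$ rounds.

Let $\rho(v)$ be the largest $r\in\{1,2,4,\ldots\}$ for which
$|B(v,r)|\ge\kappa r^3$. It exists because $\kappa\le1$. By definition,
\begin{equation}\label{eq:light}
  |B(v,s)|<\kappa s^3\qquad\text{for every power of two }s>\rho(v).
\end{equation}
We have $\rho(v)\le(n/\kappa)^{1/3}\le\max\{R,\,n/(\kappa R^2)\}$, so
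each player can compute $\rho(v)$ within the allowed time. Let
\[
  V_r=\{v:\rho(v)=r\},\qquad H=\{v:\rho(v)\ge R\}.
\]

The next lemma is a packing argument combined with known algorithms for
breaking symmetry. We prove it in Appendix~\ref{sec:centers}.

\begin{lemma}\label{lem:centers}
  Let $r<R$ be a power of two. The players can choose a set of
  \emph{centers} in $V_r$ and color it with $2^{15}$ colors, so that
  \begin{enumerate}
  \item every vertex of $V_r$ is within distance $6r$ of a center;
  \item distinct centers of the same color are more than $16r$ apart.
  \end{enumerate}
  This takes $O(r\log^* n)$ rounds deterministically. In the randomized
  case it takes $O(r(L+\log(R/r)))$ rounds, and fails with probability at
  most $\delta r/R$.
\end{lemma}

Summing over $r=1,2,4,\ldots,R/2$, all the centers are found in $O(RL)$
rounds. The total probability of failure is less than $\delta$. Assume
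that there is no failure, and start from an arbitrary profile, with
$X=\emptyset$ and $\theta=0$.

\medskip\noindent\emph{The small radii.}
For each power of two $r<R$ and each color in turn, let $Q$ be the set of
vertices of $V_r$ within distance $6r$ of a center in $V_r$ of that
color. Release $Q$ with increment $\eta=256\kappa r$.

We claim that every such release changes strategies only in
$Y=B(Q,2r-1)$. Suppose not, and let $S$ be the set of players who change.
Every component of $G[S]$ meets $Q$, so some $k\in S$ is at distance
exactly $t=2r$ from $Q$. Choose $v\in Q$ at that distance from $k$. Since
$\rho(v)=r$, inequality~\eqref{eq:light} gives
\[
  |B(k,t)|\le|B(v,4r)|<64\kappa r^3=\eta t^2/16.
\]
This contradicts Proposition~\ref{prop:growth}(2).

The set $Y$ is covered by the balls of radius $8r-1$ around the centers
of the current color. These balls are disjoint and no edge joins two of
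them. So the components of $G[Y]$ have weak diameter at most $16r$, and
by Lemma~\ref{lem:compute} the release takes $O(r)$ rounds. All these
releases together take $O(R)$ rounds, and their increments sum to less
than $2^{15}\cdot256\kappa R=2^{23}\kappa R$. Afterwards
$X=V\setminus H$.

\medskip\noindent\emph{The large radii.}
Release $H$ with increment $\eta=16\kappa R$. A vertex $k$ at distance
exactly $R$ from $H$ has $\rho(k)<R$, and so
\[
  |B(k,R)|<\kappa R^3=\eta R^2/16.
\]
As above, it follows that every release changes strategies only in
$Y=B(H,R-1)$.

To bound the components of $G[Y]$, go through the vertices $v\in H$ in
order of decreasing $\rho(v)$. Keep $v$ if $B(v,\rho(v))$ is disjoint
from the balls of the vertices kept so far. Let $H'$ be the set of kept
vertices. Every $v\in H$ is within distance $2\rho(u)$ of some $u\in H'$.
Hence the balls $B(u,3\rho(u))$ with $u\in H'$ cover $Y$. By
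disjointness,
\[
  \kappa R^2\sum_{u\in H'}\rho(u)\le\sum_{u\in H'}\kappa\rho(u)^3\le n.
\]
Consider a path in $G[Y]$. From its first vertex, jump to the last vertex
of the path that lies in the same covering ball. Then take one step along
the path, and repeat. No ball is used twice. So the distance between the
ends of the path is at most
\[
  \sum_{u\in H'}(6\rho(u)+1)\le\frac{7n}{\kappa R^2}
  =O\Big(\frac{n}{\varepsilon R}\Big).
\]
By Lemma~\ref{lem:compute}, this release also fits in the allowed time.

\medskip
Now $X=V$, and the increments sum to less than
$2^{24}\kappa R=\varepsilon$. By Lemma~\ref{lem:stable} the final profile
is $\varepsilon$-stable on $V$, and so it is an
$\varepsilon$-equilibrium. This proves Theorem~\ref{thm:sqrt}. \qed

\section{Equilibria in polylogarithmic time.}
\label{sec:polylog}

When gains are measured relative to the degree, polylogarithmic time is
enough on every graph. The game need not be pairwise here.

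\begin{theorem}\label{thm:polylog}
  Let $0<\varepsilon\le1$. A relative $\varepsilon$-equilibrium of any
  game on $n$ players can be computed
  \begin{enumerate}
  \item deterministically, in
    $\varepsilon^{-1}\log^4 n\cdot\poly(\log\log n)$ rounds;
  \item with probability at least $1-1/n$, in
    $O(\varepsilon^{-1}\log^3(n/\varepsilon))$ rounds.
  \end{enumerate}
\end{theorem}

We record some consequences before turning to the proof. They are stated
for the randomized algorithm, and each has a deterministic counterpart.

\begin{corollary}\label{cor:polylog}
  With probability at least $1-1/n$, the players can compute
  \begin{enumerate}
  \item a locally optimal cut, in $O(\Delta\log^3 n)$ rounds;
  \item a cut in which every vertex has at least a $1/2-\varepsilon$
    fraction of its neighbors on the other side, in
    $O(\varepsilon^{-1}\log^3(n/\varepsilon))$ rounds;
  \item a solution to any fixed local potential problem in the sense
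    of~\cite{BBD}, on graphs of bounded degree, in $O(\log^3 n)$ rounds.
  \end{enumerate}
\end{corollary}
\begin{proof}
  For (1) and (2), apply the theorem to the cut game, with parameters
  $1/(2\Delta)$ and $\varepsilon$ respectively.

  In (3), the potential is a sum of $n$ terms. Each depends on the labels
  in a ball of fixed radius $r$, and takes values in a fixed finite set.
  Any labeling that no single vertex can improve is a solution. The balls
  are cliques of the power graph $G^{2r}$, so after an affine rescaling
  we have a game on $G^{2r}$. In this game $d$ is bounded, and positive
  gains are bounded away from zero. A small constant $\varepsilon$
  therefore gives a solution.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:polylog}(1).}

Ghaffari and Grunau~\cite{GG} give a deterministic algorithm for the
following task, which runs in $\log^2 n\cdot\poly(\log\log n)$ rounds. It
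partitions an $n$-vertex graph into clusters of diameter $O(\log n)$, and
colors the clusters with $\chi=O(\log n)$ colors so that adjacent
clusters have different colors.

Take $\mu=d$ and $\eta=\varepsilon/\chi$. Let $t$ be the least integer
with $(1+\eta/2)^t>n^3$, so that $t=O(\varepsilon^{-1}\log^2 n)$. Run the
algorithm of~\cite{GG} on the power graph $G^{2t}$. Then release the
$\chi$ color classes one after the other, each with increment $\eta$.

Since $d(V)\le n^3$, Proposition~\ref{prop:growth}(1) shows that the
release of a class $Q$ changes strategies only in $Y=B(Q,t-1)$. Distinct
clusters in $Q$ are more than $2t$ apart, so the components of $G[Y]$
have weak diameter $O(t\log n)$. By Lemma~\ref{lem:compute}, the total
number of rounds is $t\log^2 n\cdot\poly(\log\log n)$. By
Lemma~\ref{lem:stable}, the final profile is $\varepsilon$-stable on $V$.
\qed

\subsection{Proof of Theorem~\ref{thm:polylog}(2).}

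Here each player proposes a profile that is optimal for her own weighted
potential, and each player then follows the proposal of a random nearby
leader. Set
\[
  J=\Big\lceil\log_2\frac{2n^3}{\varepsilon}\Big\rceil,\quad
  \gamma=\frac{\varepsilon}{8J},\quad
  \lambda=1-\frac\gamma2,\quad
  t=\Big\lceil\frac2\gamma\ln\frac{2n}\gamma\Big\rceil.
\]
Then $n\lambda^t\le\gamma/2$. Let $w_k(v)=\lambda^{\dist(k,v)}$ for
$v\in B(k,t)$, and $w_k(v)=0$ otherwise.

Each player $k$ draws an independent exponential random variable $Z_k$ of
mean one. The \emph{leader} $\pi(v)$ of $v$ is the $k\in B(v,t)$ that
minimizes $Z_k/w_k(v)$. Let $p_k(v)$ be the probability that $\pi(v)=k$,
and let $q_k(C)$ be the probability that every member of $C$ has leader
$k$. We say that $C$ is \emph{split} if its members do not all have the
same leader.

\begin{lemma}\label{lem:split}
  The probability $\sigma_C=1-\sum_kq_k(C)$ that a clique $C$ is split is
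  at most $\gamma$.
\end{lemma}
\begin{proof}
  Let $m_k$ and $M_k$ be the minimum and the maximum of $w_k$ on $C$. If
  $m_k>0$ then $m_k\ge\lambda M_k$, and if $m_k=0$ then
  $M_k\le\lambda^t$. In both cases $m_k\ge\lambda M_k-\lambda^t$.

  Suppose that $m_k>0$. All of $C$ has leader $k$ if $Z_k/m_k<Z_j/M_j$
  for every $j\ne k$ with $M_j>0$. This event has probability
  \[
    \frac{m_k}{m_k+\sum_{j\ne k}M_j}\ge\frac{m_k}{\sum_jM_j}.
  \]
  Since $\sum_jM_j\ge1$, summing over $k$ gives
  $\sum_kq_k(C)\ge\lambda-n\lambda^t\ge1-\gamma$.
\end{proof}

Define the weighted potential of player $k$ by
\[
  \Theta_k=\sum_{C\in\cC}q_k(C)\,\Phi^C.
\]
A \emph{phase with threshold $\theta$} turns a profile $a$ into a random
profile $a'$, as follows. Player $k$ sets the prices
\[
  c_k(v)=\theta\,d(v)\,p_k(v)+\sum_{C\ni v}\big(p_k(v)-q_k(C)\big),
\]
and chooses, by a fixed rule, a profile $b^k$ that maximizes
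\[
  U_k(b)=\Theta_k(b)-\Theta_k(a)-\sum_{v\in D(a,b)}c_k(v).
\]
Then the leaders are drawn, and each player $v$ takes
$a'_v=b^{\pi(v)}_v$.

The function $U_k$ involves only the strategies in $B(k,t)$, and its
coefficients are determined by the ball of radius $O(t)$ around $k$. A
phase therefore takes $O(t)$ rounds. We measure its progress by
\[
  F_a(\theta)=\max_b\big[\Phi(b)-\Phi(a)-\theta\,d(D(a,b))\big].
\]
This function of $\theta$ is nonnegative. It is also convex, being a
maximum of affine functions.

\begin{lemma}\label{lem:halving}
  A phase with threshold $\theta$ satisfies
  $\E F_{a'}(\theta)\le\frac12F_a(\theta-4\gamma)$.
\end{lemma}
\begin{proof}
  Let $g=\Phi(a')-\Phi(a)-\theta\,d(D(a,a'))$. By~\eqref{eq:triangle},
  \begin{equation}\label{eq:progress}
    F_{a'}(\theta)\le F_a(\theta)-g.
  \end{equation}

  If all of $C$ has leader $k$, then $\Phi^C(a')=\Phi^C(b^k)$. If $C$ is
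  split, then $\Phi^C(a')-\Phi^C(a)\ge-|C\cap D(a,a')|$. For $v\in C$,
  the probability that $\pi(v)=k$ and $C$ is split equals
  $p_k(v)-q_k(C)$. Also,
  \[
    \E\,d(D(a,a'))=\sum_k\sum_{v\in D(a,b^k)}d(v)\,p_k(v).
  \]
  Together these facts give $\E g\ge\sum_kU_k(b^k)$.

  Now let $b$ be any profile. At most $d(D(a,b))$ local potentials differ
  between $a$ and $b$. By Lemma~\ref{lem:split},
  \begin{align*}
    \sum_k\big(\Theta_k(b)-\Theta_k(a)\big)
    &=\sum_{C\in\cC}(1-\sigma_C)\big(\Phi^C(b)-\Phi^C(a)\big)\\
    &\ge\Phi(b)-\Phi(a)-\gamma\,d(D(a,b)).
  \end{align*}
  By the same lemma,
  \[
    \sum_kc_k(v)=\theta\,d(v)+\sum_{C\ni v}\sigma_C
    \le(\theta+\gamma)\,d(v).
  \]
  Since $U_k(b^k)\ge U_k(b)$ for every $k$, maximizing over $b$ yields
  $\E g\ge F_a(\theta+2\gamma)$.

  Finally, by~\eqref{eq:progress} and convexity,
  \begin{align*}
    \E F_{a'}(\theta)&\le F_a(\theta)-F_a(\theta+2\gamma)\\
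    &\le\tfrac12\big[F_a(\theta-4\gamma)-F_a(\theta)\big]
    \le\tfrac12F_a(\theta-4\gamma).\qedhere
  \end{align*}
\end{proof}

Start from any profile, for which $F(0)\le|\cC|\le n^2$. Run $J$
independent phases with thresholds
$4\gamma,8\gamma,\ldots,4J\gamma=\varepsilon/2$. By
Lemma~\ref{lem:halving}, the final profile $a$ satisfies
\[
  \E F_a(\varepsilon/2)\le2^{-J}n^2\le\frac{\varepsilon}{2n}.
\]
If some player $v$ can gain more than $\varepsilon d(v)$, then
$F_a(\varepsilon/2)>\varepsilon/2$. By Markov's inequality, this has
probability at most $1/n$. The number of rounds is
$O(Jt)=O(\varepsilon^{-1}\log^3(n/\varepsilon))$. \qed

\section{A lower bound.}

By Proposition~\ref{prop:growth}(1), the effect of a release in the cut
game reaches a distance of $O(\Delta\log n)$, when the increment is of
order $1/\Delta$. We now show that influence really can travel about this
far, and that no algorithm can avoid it.

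\begin{theorem}\label{thm:lower}
  Let $676\le\Delta\le\sqrt n$. Suppose that a non-signaling algorithm
  with locality $T$ finds a locally optimal cut with probability greater
  than $1/2$ on every connected $n$-vertex graph of maximum degree at
  most $\Delta$. Then
  \[
    T=\Omega\big(\Delta\log(2n/\Delta^2)\big).
  \]
\end{theorem}

We have not tried to optimize the constant $676$.

It is natural to try a tree in which many children outvote their parent,
as in the binary tree example of~\cite{BT}. The difficulty is that the
two sides of a cut are symmetric, so nothing forces distant leaves to
vote alike. We therefore encode a bit as the \emph{product} of two signs,
which does not depend on how the sides are named. Such bits can be
combined using the identity
\begin{equation}\label{eq:maj}
  x+y+z-2\maj(x,y,z)=xyz,\qquad x,y,z\in\{-1,1\}.
\end{equation}

\subsection{Gates and wires.}
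Fix a positive integer $h$. Our graphs consist of disjoint independent
sets, called \emph{classes}. To \emph{join} two classes is to add all the
edges between them. A class \emph{has value} $x\in\{-1,1\}$ in a cut if
all of its vertices play $x$.

A \emph{gate} is a class of size $2h$. A \emph{wire} from a gate $P$ to a
gate $P'$ is a sequence of classes
\[
  P=W_0,\ W_1,\ \ldots,\ W_{2h},\ W_{2h+1}=P',
\]
in which consecutive classes are joined and
\[
  |W_{2j}|=2h-j,\qquad|W_{2j+1}|=3h-j\qquad(0\le j\le h).
\]
The inner classes $W_1,\ldots,W_{2h}$ belong to this wire alone and have
no other neighbors. They contain $4h^2$ vertices in total.

\begin{lemma}\label{lem:gate}
  Fix a locally optimal cut. Let $P$ be a gate with $\ell$ outgoing
  wires, all of whose neighbors lie in wires. Suppose that the source of
  each incoming wire has a value, and let $s$ be the sum of these values,
  with one term for each wire. If $|s|>3\ell$, then $P$ has value
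  $-\sign(s)$.
\end{lemma}
\begin{proof}
  In a wire we have $|W_{i-1}|>|W_{i+1}|$ for $1\le i\le2h$. So if
  $W_{i-1}$ has value $x$, then $W_i$ has value $-x$. Hence the last
  inner class, which has size $h$, has the same value as the source.

  For a vertex of $P$, the strategies of the neighbors in incoming wires
  thus sum to $hs$. There are $3h\ell<h|s|$ other neighbors. So a strict
  majority of the neighbors play $\sign(s)$.
\end{proof}

\subsection{The amplifier.}
Take the complete $26$-ary tree of depth $q$, and build a graph $G_q$ as
follows.
\begin{itemize}
\item For every node $u$, add gates $X_u$ and $Y_u$, and a single vertex
  $z_u$ joined to $X_u$.
\item For every node $u$ with a parent $p$, add a gate $M_u$. From each
  of $X_u$, $Y_u$ and $X_p$, run seven wires to $M_u$ and one wire to
  $Y_p$. Run two wires from $M_u$ to $Y_p$.
\item For every leaf $u$, run $26$ wires from $X_u$ to $Y_u$.
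\end{itemize}
We also allow a path of any length to be attached to $z_u$, for one leaf
$u$.

The gate $X_u$ has no incoming wires. Its number of outgoing wires is
even and at most $26\cdot8+8=216$. So its vertices have odd degree, at
most $648h+1$. The gate $Y_u$ has at most $130$ incoming and $8$ outgoing
wires, and $M_u$ has $21$ incoming and $2$ outgoing wires. It follows
that $G_q$ has maximum degree at most $676h$. It is also connected.

Each node of the tree accounts for at most $52$ wires, three gates and
one further vertex, and so for at most $215h^2$ vertices. Thus, without
the attached path, $G_q$ has at most $26^{q+2}h^2$ vertices.

\begin{lemma}\label{lem:parity}
  In every locally optimal cut of $G_q$, the gates $X_u$ and $Y_u$ have
  values $x_u$ and $y_u$. If $u$ is at height $j$ above the leaves, then
  $x_uy_u=(-1)^{j+1}$.
\end{lemma}
\begin{proof}
  The vertices of $X_u$ all have the same neighbors, and the number of
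  these is odd. Each vertex of $X_u$ must oppose their majority, so $X_u$
  has a value.

  We proceed by induction on $j$. If $u$ is a leaf, then
  Lemma~\ref{lem:gate} applies to $Y_u$ with $s=26x_u$ and $\ell\le8$.
  Hence $y_u=-x_u$.

  Let $p$ have height $j\ge1$, and let $u$ be a child of $p$.
  Lemma~\ref{lem:gate} applies to $M_u$ with $s=7(x_u+y_u+x_p)$ and
  $\ell=2$. So $M_u$ has value $-\maj(x_u,y_u,x_p)$. By~\eqref{eq:maj}
  and the induction hypothesis, the sum of the inputs to $Y_p$ is
  \[
    \sum_u\big[x_u+y_u+x_p-2\maj(x_u,y_u,x_p)\big]
    =\sum_ux_uy_ux_p=26(-1)^jx_p,
  \]
  where $u$ ranges over the children of $p$. Since $26>3\cdot8$, the gate
  $Y_p$ has value $(-1)^{j+1}x_p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
  Let $h=\lfloor\Delta/676\rfloor$ and
  $q=1+\lfloor\log_{26}(n/\Delta^2)\rfloor$. Then $26^{q+3}h^2\le n$. By
  attaching paths, we can make both $G_q$ and $G_{q+1}$ have exactly $n$
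  vertices. Both graphs have maximum degree at most $\Delta$.

  Let the level of $X_u$, $Y_u$ and $M_u$ be the depth of $u$. A wire has
  length $2h+1$, and its ends differ in level by at most one. So the
  gates of level $q$ are at distance at least $q(2h+1)$ from the two
  gates of the root. The graphs $G_q$ and $G_{q+1}$ differ only in parts
  that are reached from the root through gates of level $q$. Give their
  common part the same identifiers and port numbers.

  Pick one vertex in each of the two gates of the root. If $T<q(2h+1)$,
  then the product of their outputs has the same law in both graphs. By
  Lemma~\ref{lem:parity}, a correct output has product $(-1)^{q+1}$ in
  $G_q$ and $(-1)^q$ in $G_{q+1}$. On one of the two graphs, the
  algorithm then succeeds with probability at most $1/2$. Hence
  $T\ge q(2h+1)=\Omega(\Delta\log(2n/\Delta^2))$.
\end{proof}

\appendix
\section{Choosing the centers.}
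\label{sec:centers}

We use two known deterministic algorithms. Both run in $O(\log^* m)$
rounds on graphs that have at most $m$ vertices and distinct identifiers
of $O(\log m)$ bits.
\begin{itemize}
\item Fix a polynomial $f$, and suppose that for each $j\ge1$, no ball of
  radius $j$ contains an independent set of size greater than $f(j)$.
  Then a maximal independent set can be computed (Schneider and
  Wattenhofer~\cite{SW}).
\item Fix a constant $K$, and suppose that all degrees are less than $K$.
  Then a proper coloring with $K$ colors can be computed
  (Linial~\cite{Linial}, followed by a constant number of greedy
  recoloring steps).
\end{itemize}

\begin{proof}[Proof of Lemma~\ref{lem:centers}]
  Let $\Gamma$ be the graph on $V_r$ in which two vertices are adjacent
  if their distance in $G$ is at most $2r$. The members of an independent
  set of $\Gamma$ have disjoint $r$-balls in $G$, each of size at least
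  $\kappa r^3$. If they are all within $j$ steps of $v$ in $\Gamma$, then
  these balls lie in $B(v,(2j+1)r)$. Rounding the radius up to a power of
  two and using~\eqref{eq:light}, we see that this ball has fewer than
  $8(2j+1)^3\kappa r^3$ vertices. So $\Gamma$ and all its induced
  subgraphs satisfy the hypothesis of~\cite{SW}, with $f(j)=8(2j+1)^3$.

  Suppose that we have a set $U\subseteq V_r$ of at most $m$ vertices,
  with distinct identifiers of $O(\log m)$ bits, such that
  $V_r\subseteq B(U,4r)$. Compute a maximal independent set of
  $\Gamma[U]$, and let its members be the centers. Every vertex of $V_r$
  is then within distance $6r$ of a center.

  The centers within distance $16r$ of a center $v$ have disjoint
  $r$-balls inside $B(v,32r)$. By~\eqref{eq:light} there are fewer than
  $2^{15}$ of them. We can therefore color the centers with $2^{15}$
  colors as required. One round of either algorithm is simulated by
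  $O(r)$ rounds in $G$, so the total time is $O(r\log^* m)$. In the
  deterministic case we take $U=V_r$ and $m=n$, and we are done.

  In the randomized case we find a smaller set $U$. Let
  \[
    N=2^{24}L(R/r)^3,\qquad\delta'=\frac{\delta r}{3R},\qquad
    m=\big\lceil(N/\delta')^2\big\rceil.
  \]
  Since $n/\varepsilon\le R^2L$, we have $n/(\kappa r^3)\le N$. Each
  vertex of $G$ marks itself independently with probability
  $\min\{1,N/(\delta'\kappa r^3)\}$. Each marked vertex that has a member
  of $V_r$ within distance $r$ nominates one such member. Let $U$ be the
  set of nominees, and let each of them draw a new identifier uniformly
  from $\{1,\ldots,m^3\}$. There are three ways to fail.

  First, $U$ may not cover $V_r$. For the analysis, fix a maximal
  independent set $I$ of $\Gamma$; it has at most $N$ members. For
  $v\in I$, the probability that $B(v,r)$ contains no marked vertex is at
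  most $e^{-N/\delta'}\le\delta'/N$. So with probability at least
  $1-\delta'$, every member of $I$ is within distance $2r$ of $U$. In
  that case $V_r\subseteq B(U,4r)$.

  Second, $U$ may be too large. The expected number of marked vertices is
  at most $N^2/\delta'$, so $|U|>m$ has probability at most $\delta'$.

  Third, if $|U|\le m$, two of the new identifiers coincide with
  probability at most $1/m\le\delta'$.

  The probability of failure is thus at most $3\delta'=\delta r/R$. In
  case of failure the players simply stop at the scheduled time. Finally,
  $m$ is bounded by a polynomial in $L$, $R/r$ and $1/\delta$. Hence
  $\log^* m=O(L+\log(R/r))$, which gives the stated running time.
\end{proof}

\end{document}
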